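\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\aQ}{\overline{\mathbb{Q}}}
\newcommand{\aF}{\overline{\mathbb{F}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rhobar}{\bar\rho}
\newcommand{\rhou}{\boldsymbol{\rho}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\vep}{\varepsilon}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Serre's conjecture in level one]
{On Serre's conjecture in level one: a proof by $2$-adic interpolation}
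\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a new proof of Khare's theorem that an odd irreducible
representation $G_\Q\to\GL_2(\aF_p)$ unramified outside $p$ comes from a
cusp form on $\SL_2(\Z)$ of the weight predicted by Serre. Like the earlier
proofs, it begins with the minimal compatible system of Khare and
Wintenberger. From there on it uses no modularity lifting theorem and no
induction. We write down the $q$-series of the system and prove that it is a
modular form, by a $2$-adic Schwarz lemma and Siegel's lemma.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime and let $\rhobar:G_\Q\to\GL_2(\aF_p)$ be continuous, odd
and irreducible. In \cite{Serre87} Serre attached to $\rhobar$ a weight
$k(\rhobar)\ge2$ and a level, and predicted that $\rhobar$ is the reduction
of the representation of a cuspidal eigenform with these invariants. The
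level is one exactly when no prime other than $p$ ramifies in $\rhobar$.
Embeddings of $\aQ$ in $\C$ and in every $\aQ_\ell$ are fixed throughout.

\subsection{The main result}

\begin{theorem}[Khare \cite{Khare}]\label{main}
If $\rhobar$ is unramified outside $p$, then it arises from an eigenform in
$S_{k(\rhobar)}(\SL_2(\Z))$.
\end{theorem}

For $p=2$ and $p=3$ there is no such $\rhobar$, by Tate \cite{Tate} and
Serre \cite[p.~710]{SerreOe}. For larger $p$, the proofs known to us have
two halves. The first half, due to Khare and Wintenberger \cite{KW} and
resting on Taylor's potential modularity, places $\rhobar$ in a compatible
system of level one. The second half proves that this system is modular, and
has been carried out in three ways.

Khare \cite{Khare} uses induction, lowering the weight by means of further
compatible systems and an auxiliary prime. Dieulefait \cite{D07} shortens the
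inductive step by conjugating the coefficients. Both arguments need the
lifting theorems of Skinner--Wiles and Kisin, the reductions of potentially
Barsotti--Tate representations, estimates for gaps between primes, and
results on semistable abelian varieties with one bad prime \cite{Schoof}.
Dieulefait and Pacetti \cite{DP} remove the induction on the weight by
passing to the prime $5$. They keep the theorems of Skinner--Wiles and
Schoof, and add the cases of the Fontaine--Mazur conjecture proved by Kisin
\cite{Kisin}, Pan \cite{PanFM} and others with the $p$-adic Langlands
correspondence. One can now go further and quote that conjecture at $3$
\cite{Zhang} or at $2$ \cite{OAI}. This moves the whole of the second half
into the theorem quoted.

We keep the first half, and replace the second by a direct proof of the
following statement. Write $\chi$ for the $2$-adic cyclotomic character,
which has Sen weight $1$ in our convention. For even $k\ge2$, call a
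continuous $\rho:G_\Q\to\GL_2(\aQ_2)$ a \emph{representation of weight $k$}
if it is unramified outside $2$, has determinant $\chi^{k-1}$, and has
Hodge--Tate--Sen weights $0$ and $k-1$ at $2$. Define $a_n(\rho)$ for odd
$n\ge1$ by multiplicativity and
\begin{equation}\label{euler}
\sum_{j\ge0}a_{\ell^j}(\rho)X^j=\det\bigl(1-X\rho(\Frob_\ell)\bigr)^{-1},
\end{equation}
where $\Frob_\ell$ is an arithmetic Frobenius at the odd prime $\ell$.

\begin{theorem}\label{two}
Let $\rho$ be a representation of weight $k$. Suppose that there are a number
field $K$ and a constant $C$ such that, for every odd prime $\ell$, the
number $a_\ell(\rho)$ lies in $\cO_K$ and all its conjugates have complex
absolute value at most $\ell^C$. Then
\[
F=\sum_{n\ \mathrm{odd}}a_n(\rho)q^n
\]
belongs to $M_k(\Gamma_0(M))$ for some $M$.
\end{theorem}

The interest of Theorem \ref{two} is in its proof. Besides standard facts on
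elliptic modular forms and their Galois representations, it uses Tate's
theorem for $p=2$, the analytic variation of Sen weights, Sturm's bound,
Siegel's lemma and Dirichlet's theorem on primes. These are all older than
the first modularity lifting theorem. None of the inputs listed above for
the second half is needed, and only one compatible system is constructed.
Lifting theorems over totally real fields do remain inside the first half,
which we quote in Section \ref{lift}. Nothing from \cite{Khare} is used.

\subsection{Sketch of proof}

The idea is to regard $\rho$, together with the level one eigenforms of
\emph{all} weights, as points of one $2$-adic surface. The eigenforms are so
numerous that a linear relation satisfied by their coefficients is nearly
satisfied at $\rho$. The product formula then turns approximate relations
into an exact one. The steps are these.

\begin{itemize}
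\item Up to twist, the odd $2$-adic representations unramified outside $2$
are parametrised by an open bidisc. The square of the difference of the Sen
weights is an analytic function $\delta$ on it. The eigenforms of weight $k$
give about $k/12$ points on the curve $\delta=(k-1)^2$, all within the bidisc
of radius $1/2$ (Section \ref{family}).
\item On the double cover $\sigma^2=\delta$, a function bounded by $1$ which
vanishes at the eigenforms of weight at most $W$ is exponentially small in
$W$ (Section \ref{schwarz}).
\item Restrict $F$ to an arithmetic progression, raise it to a power, and
divide by a power of $E_4$ to reach weight $0$. The previous step shows that
the result is $2$-adically overconvergent (Section \ref{over}).
\item Since $F$ has integral coefficients of polynomial growth, that series
is algebraic over $\C(j)$. So $F$ is modular for a subgroup of finite index,
and the Hecke relations force this subgroup to contain some $\Gamma_0(M)$
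(Section \ref{lemmas}).
\end{itemize}

Several of these steps have antecedents. The explicit parameter space at $2$
is found in work of Chenevier \cite{Chenevier} and Bella\"iche
\cite{Bellaiche}, and the bound $1/2$ is a weak form of Hatada's congruences
\cite{Hatada}. That a Sen weight $0$ should imply overconvergence is the
converse of a conjecture of Gouv\^ea. Pan \cite{PanLA} proved a result of
this kind using completed cohomology, and Sections \ref{schwarz} and
\ref{over} are an elementary substitute for it in our case. The algebraicity
step is a variant of Andr\'e's criterion \cite[Ch.~VIII]{Andre}, in the
tradition of Borel and Dwork. The idea of applying such criteria to
$q$-expansions is taken from Calegari, Dimitrov and Tang \cite{CDT}. We have
not seen the Schwarz lemma of Section \ref{schwarz} elsewhere, nor this
route to the modularity of a Galois representation.

\section{Liftings and compatible systems}\label{lift}

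This section records the two known results which reduce Theorem \ref{main}
to Theorem \ref{two}. Let $p\ge5$, and let $\rhobar$ be as in Theorem
\ref{main}. Its determinant is $\bar\chi_p^{\,k(\rhobar)-1}$, where
$\bar\chi_p$ is the mod $p$ cyclotomic character, so $k(\rhobar)$ is even.
Some twist of $\rhobar$ by a power of $\bar\chi_p$ has weight at most $p+1$.

\begin{theorem}[Khare--Wintenberger, Taylor, Dieulefait]\label{KW}
Suppose that $k=k(\rhobar)\le p+1$ and that $\rhobar$ is irreducible on
$G_{\Q(\mu_p)}$. There are a number field $K$, elements $a_\ell\in K$ indexed
by the primes, and continuous semisimple representations
$\rho_\lambda:G_\Q\to\GL_2(\aQ_\lambda)$ for $\lambda\in\{2,p\}$, such that:
\begin{enumerate}
\item[(i)] $\rho_p$ lifts $\rhobar$;
\item[(ii)] for $\ell\ne\lambda$, $\rho_\lambda$ is unramified at $\ell$, and
$\rho_\lambda(\Frob_\ell)$ has characteristic polynomial
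$X^2-a_\ell X+\ell^{k-1}$;
\item[(iii)] for some totally real field $K'$, the $\rho_\lambda|_{G_{K'}}$
are the representations attached to a cuspidal Hilbert newform $\pi$ of
parallel weight $k$.
\end{enumerate}
\end{theorem}

These are two members of the compatible system through a minimal crystalline
lift. The result goes back to \cite[Theorems 2.1 and 3.1]{KW}. For a
formulation that includes the $2$-adic member see
\cite[I, Theorem 5.1(1)]{KW2}. It is proved in part II of \cite{KW2}, and is
an input to the induction in part I, not a consequence of it. Property (iii)
is part of the construction, which applies Brauer induction to the descents
of $\pi$ \cite{Tay02,Tay06,D04}.

\begin{lemma}\label{hyp}
The representation $\rho_2$ satisfies the hypotheses of Theorem \ref{two}.
\end{lemma}

\begin{proof}
The $2$-adic representation of $\pi$ is Hodge--Tate with weights $0,k-1$ at
the places above $2$ \cite[Theorem 1]{Skinner}. Sen weights do not change on
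restriction to an open subgroup, so $\rho_2$ has weight $k$.

Let $\ell$ be odd, let $\alpha$ be a root of $X^2-a_\ell X+\ell^{k-1}$, and
let $v$ be a place of $K'$ of norm $\ell^f$. By (ii) and local--global
compatibility \cite{Carayol,Tay89}, $\pi$ is unramified at $v$, and
$\alpha^f$ is a root of $X^2-a_v(\pi)X+\ell^{f(k-1)}$. The Hecke eigenvalue
$a_v(\pi)$ is an algebraic integer. Its conjugates are eigenvalues of the
conjugates of $\pi$, hence are $O(\ell^{fk/2})$ by the trivial bound. So
$\alpha$ is an algebraic integer whose conjugates are $O(\ell^{k/2})$.
\end{proof}

The second result is weight optimisation. We need it only for twists and for
dihedral representations.

\begin{theorem}[Serre, Ribet, Edixhoven]\label{weight}
If a twist of $\rhobar$ by a power of $\bar\chi_p$ arises from a cuspidal
eigenform of weight $\ge1$ and level $p^r$, $r\ge0$, then $\rhobar$ arises
from an eigenform in $S_{k(\rhobar)}(\SL_2(\Z))$.
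\end{theorem}

Indeed, multiplication by $E_{p-1}$ makes the weight at least $2$,
\cite[Theorem 2.1]{Ribet} removes $p$ from the level, the operator $q\,d/dq$
removes the twist, and \cite[Theorem 4.5]{Edix} gives a mod $p$ eigenform of
level one and weight $k(\rhobar)$. As $p\ge5$, its eigenvalues lift to
characteristic $0$ by the Deligne--Serre lemma.

\section{Representations unramified outside $2$}\label{family}

Let $\C_2$ be the completion of $\aQ_2$ and $\cO$ its ring of integers. In
Sections \ref{family}--\ref{over}, $|\cdot|$ is the absolute value of $\C_2$,
with $|2|=1/2$. Radii are taken in $2^\Q\cap(0,1)$, and $B(t)$ is the bidisc
$|x|,|y|\le t$ in $\C_2^2$.

\subsection{A family with two parameters}

Let $\Pi$ be the Galois group of the maximal pro-$2$ extension of $\Q$
unramified outside $2$ and $\infty$. Choose a complex conjugation $c\in\Pi$,
and $g\in\Pi$ with $\chi(g)=5$. The following lemma is classical
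\cite{Mark}.

\begin{lemma}\label{free}
The group $\Pi$ is the pro-$2$ group with generators $c,g$ and the single
relation $c^2=1$. The subgroup $\Pi'$ fixing $\Q(i)$ is free pro-$2$ on $g$
and $cgc$.
\end{lemma}

\begin{proof}
The Frattini quotient of $\Pi$ is $\mathrm{Gal}(\Q(\mu_8)/\Q)$. So $c$ and
$g$ generate $\Pi$, and $g$ and $cgc$ generate $\Pi'$. The ring $\Z[i,1/2]$
has trivial Picard and Brauer groups, and its units modulo squares form a
group of order $4$. By Kummer theory $\dim H^1(\Pi',\F_2)=2$ and
$H^2(\Pi',\F_2)=0$. Thus $\Pi'$ is free of rank $2$, and any two generators
are a basis. Finally $\Pi=\Pi'\rtimes\langle c\rangle$.
\end{proof}

We may therefore define $\rhou:\Pi\to\GL_2(\Z_2[[x,y]])$ by
\[
\rhou(g)=\begin{pmatrix}1+x&1\\x&1\end{pmatrix},\qquad
\rhou(c)=\begin{pmatrix}1&0\\y-x&-1\end{pmatrix},
\]
since both matrices are upper unipotent modulo $(2,x,y)$ and the second has
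square $1$. The determinant of $\rhou$ is the quadratic character $\omega$ of
$\Q(i)$, and
\[
\tr\rhou(c)=0,\qquad\tr\rhou(g)=2+x,\qquad\tr\rhou(cg)=y.
\]
Define $\mathbf a_n=a_n(\rhou)\in\Z_2[[x,y]]$ as in \eqref{euler}, and write
$\rhou_z$ for the specialisation of $\rhou$ at a $\aQ_2$-point $z$ of the
open unit bidisc.

By a theorem of Sen \cite{Sen} (see also \cite{BC}), the coefficients of the
Sen polynomial of an analytic family of representations of $G_{\Q_2}$ are
analytic functions. Taking the discriminant, we obtain a power series
$\delta(x,y)$, convergent on every $B(t)$, such that $\delta(z)$ is the
square of the difference of the Sen weights of $\rhou_z$.

Let $\kappa:\Z_2^\times\to\aQ_2^\times$ be the continuous character with
$\kappa(-1)=1$ and $\kappa(5)=\sqrt5$. We have
$\kappa(n)=\exp(\frac12\log n)$ for $n\equiv1\pmod 8$. Viewed as a character
of $\Pi$ through $\chi$, it satisfies $\kappa^2=\omega\chi$.

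\begin{lemma}\label{point}
A representation $\rho$ of weight $k$ factors through $\Pi$. The point
\[
z=z(\rho)=\bigl(\kappa(5)^{1-k}\tr\rho(g)-2,\ \kappa(5)^{1-k}\tr\rho(cg)\bigr)
\]
lies in the open unit bidisc, and
\begin{equation}\label{special}
a_n(\rho)=\kappa(n)^{k-1}\mathbf a_n(z),\qquad\delta(z)=(k-1)^2.
\end{equation}
\end{lemma}

\begin{proof}
By Tate \cite{Tate}, a continuous representation $G_\Q\to\GL_2(\aF_2)$
unramified outside $2$ is reducible. Its two characters have odd order and
are unramified outside $2$, so they are trivial. Hence $\rho$ has pro-$2$
image, and its traces lie in the maximal ideal of $\cO$.

The representations $\rho\otimes\kappa^{1-k}$ and $\rhou_z$ both have
determinant $\omega$, and they have the same traces at $c$, $g$ and $cg$. By
the Cayley--Hamilton identity, these data determine the trace of every word
in $c$ and $g$. So the two representations have the same semisimplification,
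which gives \eqref{special}.
\end{proof}

\begin{lemma}\label{simple}
The series $\delta$ has zero constant term and nonzero linear term.
\end{lemma}

\begin{proof}
Take $z=(w+w^{-1}-2,0)$ with $w\in\aQ_2$ and $|w-1|<1$. Then $\rhou_z(g)$ has
eigenvalues $w^{\pm1}$. The matrix $\rhou_z(cg)$ has trace $0$ and
determinant $-1$, so its square is $1$ and $\rhou_z(cgc)=\rhou_z(g)^{-1}$.
Let $\nu:\Pi'\to\Z_2$ send $g$ to $1$ and $cgc$ to $-1$. The
semisimplification of $\rhou_z|_{\Pi'}$ is then $w^\nu\oplus w^{-\nu}$.

The Sen weight of a character of $G_{\Q_2(i)}$, at a fixed embedding, is a
linear function of the derivative at $1$ of the corresponding character of
$\Z_2[i]^\times$. For $w^\nu$ it is therefore a constant multiple of
$\log w$. Thus
\[
\delta\bigl((w-1)^2/w,\,0\bigr)=\lambda(\log w)^2
\]
with $\lambda$ independent of $w$. Letting $w\to1$ gives
$\delta(x,0)=\lambda x+O(x^2)$.

To see that $\lambda\ne0$, take the $2$-adic Tate module of the elliptic
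curve $Y^2=X^3-X$. It is a representation of weight $2$, and it is induced
from $\Q(i)$, so $cg$ has trace $0$ on it. By Lemma \ref{point} it gives a
point with $y=0$ and $\delta=1$.
\end{proof}

\subsection{Classical points}

If $f\in S_k(\SL_2(\Z))$ is a normalised eigenform, its $2$-adic
representation $\rho_f$ has weight $k$, by Deligne and Faltings
\cite{Faltings}. Let $Z_k$ be the set of the points $z(\rho_f)$.

\begin{lemma}\label{many}
For even $k\ge2$ we have $\#Z_k\ge k/12-2$ and $Z_k\subset B(1/2)$.
\end{lemma}

\begin{proof}
By \eqref{special} and strong multiplicity one,
$\#Z_k=\dim S_k(\SL_2(\Z))$, which gives the first claim. For the second, by
Chebotarev's theorem it is enough to show that $a_\ell(f)/2$ is an algebraic
integer for odd primes $\ell$. This is contained in \cite{Hatada}, and here
is a short proof.

The group $\Gamma=\Gamma(2)/\{\pm1\}$ is free. As $X(2)$ has genus $0$, the
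group $H^1(\Gamma,\Z)$ is Eisenstein and $T_\ell$ acts on it by $\ell+1$. So
$T_\ell$ kills $H^1(\Gamma,\F_2)$. Put $V=\mathrm{Sym}^{k-2}\Z^2$. The
matrices in $\Gamma(2)\mat100\ell\Gamma(2)$ act trivially on $V/2V$, so
$T_\ell$ kills $H^1(\Gamma,V/2V)$, and with it the submodule
$H^1(\Gamma,V)/2H^1(\Gamma,V)$. Hence $T_\ell/2$ preserves the lattice
$H^1(\Gamma,V)/\text{torsion}$. By the Eichler--Shimura isomorphism,
$a_\ell(f)/2$ is one of its eigenvalues.
\end{proof}

\section{A Schwarz lemma}\label{schwarz}

Let $\cT_t$ be the ring of series $h=\sum h_{ij}x^iy^j$ over $\C_2$ which
converge on $B(t)$. It carries the multiplicative norm
\[
|h|_t=\max_{i,j}|h_{ij}|t^{i+j}=\max_{z\in B(t)}|h(z)|.
\]
For $h\ne0$, let $\deg_th$ be the largest $i+j$ at which the first maximum is
attained. If we rescale the variables and $h$ so that $t=|h|_t=1$, this is
the total degree of the reduction of $h$. So $\deg_t$ is additive on
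products. Two further properties are immediate from the definition:
\begin{align}
|h|_t&\le(t/r)^{\deg_th}\,|h|_r&&\text{if }t<r\text{ and }h\in\cT_r,\label{decay}\\
|h-h'|_t&=\max(|h|_t,|h'|_t)&&\text{if }\deg_th\ne\deg_th'.\label{nocancel}
\end{align}
Fix radii $1/2<s<r<1$. Since $\delta=11^2$ on $Z_{12}$, we have
$|\delta|_r\ge|\delta|_s\ge1$.

\subsection{Functions on the bidisc}

The next lemma plays the part of B\'ezout's theorem for the curves $h=0$ and
$\delta=(k-1)^2$.

\begin{lemma}\label{degree}
There is $\vep_0>0$ with the following property for all large $W$. If
$h\in\cT_s$ is nonzero and vanishes on $Z_k$ for every even $k\le W$, then
$\deg_sh\ge\vep_0W$.
\end{lemma}

\begin{proof}
Put $d=\deg_sh$ and $R=|\delta|_s$. As $h$ has a zero, $d\ge1$. We may assume
that $d+1\le W/4$.

A change of coordinates $(x,y)\mapsto(x+\lambda y,y)$ with $\lambda\in\cO$
preserves the bidiscs, norms and degrees. The residue field of $\cO$ is
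infinite, so we can choose $\lambda$ such that, in the new coordinates,
$|h|_s$ is attained at the monomial $y^d$ and $x$ is injective on each $Z_k$
with $k\le W$. By Weierstrass division, $\cT_s/(h)$ is then free of rank $d$
over the ring of series in $x$ which converge for $|x|\le s$.

Let $H(x,T)$ be the characteristic polynomial of multiplication by $\delta$
on this module. It is monic of degree $d$ in $T$. For $|x_0|\le s$, the roots
of $H(x_0,T)$ are the values of $\delta$ at the zeros of $h$ in $B(s)$ with
first coordinate $x_0$. Hence, for even $k\le W$, the function
$H(x,(k-1)^2)$ is bounded by $R^d$ on $|x|\le s$. By \eqref{special} and
Lemma \ref{many} it has at least $k/12-2$ distinct zeros in $|x|\le1/2$.
Dividing by the corresponding linear factors, we get
\begin{equation}\label{small}
|H(0,(k-1)^2)|\le R^d(2s)^{2-k/12}.
\end{equation}

We now use that a monic polynomial cannot be very small at many integers.
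Choose even integers $k_i=k_0+2i$ in $[W/2,W]$, for $0\le i\le d$, and put
$T_i=(k_i-1)^2$. Then
\[
T_i-T_j=4(i-j)(k_0+i+j-1).
\]
Fix $i$. The $2$-adic valuation of $\prod_{j\ne i}(i-j)=\pm\, i!\,(d-i)!$ is
at most $d$. The numbers $k_0+i+j-1$, for $0\le j\le d$, are consecutive
integers in $[1,W]$. At most $d/2^e+1$ of them are divisible by $2^e$, so
their product has valuation at most $d+\log_2W$. Therefore
\[
\prod_{j\ne i}|T_i-T_j|\ge16^{-d}W^{-1}.
\]
Lagrange's formula for the leading coefficient of $H(0,T)$ reads
\[
1=\sum_{i=0}^d\frac{H(0,T_i)}{\prod_{j\ne i}(T_i-T_j)}.
\]
With \eqref{small} it gives $1\le W(16R)^d(2s)^{2-W/24}$. Since $2s>1$, the
lemma follows on taking logarithms.
\end{proof}

\subsection{Functions on the double cover}

To have the weight itself available as a function, we adjoin a square root of
$\delta$. Put
\[
A=\cT_r[\sigma]/(\sigma^2-\delta),\qquad
\|u+v\sigma\|=\max\bigl(|u|_r,\ |v|_r|\delta|_r^{1/2}\bigr).
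\]
This norm is complete and submultiplicative. Its unit ball $A^\circ$ is a
ring containing $\Z_2[[x,y]]$. Let $\rho$ be a representation of weight $k$
with $z=z(\rho)\in B(s)$. By \eqref{special}, there is a continuous
homomorphism $A\to\C_2$ given by
\[
\varphi=u+v\sigma\longmapsto\varphi(\rho)=u(z)+(k-1)v(z),
\]
and it maps $A^\circ$ into $\cO$. This applies in particular to every
$\rho_f$.

\begin{prop}\label{key}
There is $\vep>0$ with the following property for all large $W$. Suppose that
$\varphi\in A^\circ$ and that $\varphi(\rho_f)=0$ for all cuspidal eigenforms
$f$ of level one and weight at most $W$. Then
$|\varphi(\rho)|\le2^{-\vep W}$ for every $\rho$ as above.
\end{prop}

\begin{proof}
Write $\varphi=u+v\sigma$ and $h=u^2-\delta v^2$. Then $|u|_r$, $|v|_r$ and
$|h|_r$ are at most $1$, and $h$ vanishes on $Z_k$ for all even $k\le W$. By
Lemma \ref{degree} and \eqref{decay},
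\[
|h|_s\le(s/r)^{\vep_0W}.
\]
This is of course also true if $h=0$.

By Lemma \ref{simple} we can fix a radius $\eta<s$, independent of $\varphi$
and $W$, with $\deg_\eta\delta=1$. If $u$ and $v$ are nonzero, then
$\deg_\eta(u^2)$ is even and $\deg_\eta(\delta v^2)$ is odd. So by
\eqref{nocancel} we have in all cases
\[
\max\bigl(|u|_\eta^2,\ |\delta|_\eta|v|_\eta^2\bigr)=|h|_\eta\le|h|_s
\le(s/r)^{\vep_0W}.
\]
Write $s=\eta^\theta r^{1-\theta}$ with $0<\theta<1$. Comparing monomials
shows that $|u|_s\le|u|_\eta^\theta|u|_r^{1-\theta}\le|u|_\eta^\theta$, and
likewise for $v$. Thus $|\varphi(\rho)|\le\max(|u|_s,|v|_s)$ is at most a
fixed constant times $(s/r)^{\theta\vep_0W/2}$.
\end{proof}

\section{Overconvergence}\label{over}

Fix a representation $\rho$ of weight $k$. Choose the radii $1/2<s<r<1$ so
that $z(\rho)\in B(s)$. Then choose a power of two $N\ge8$ such that
$\|N\sigma\|\le1/8$. Let $E=E_4=1+240q+\cdots$, so that $E\equiv1\pmod{16}$.
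For odd $e$ with $0<e<N$, put
\[
F_e(\rho)=\sum_{n\equiv e\ (\mathrm{mod}\ N)}a_n(\rho)q^n,\qquad
G_e(\rho)=F_e(\rho)^N/E^{Nk/4}.
\]
We use the same notation, with the same $N$, for representations of other
weights. We shall approximate $G_e(\rho)$ by modular functions.

For $m\ge1$, let $\Lambda_m$ be the group of series $\phi/E^m$, where
$\phi\in M_{4m}(\Gamma_1(N^2))$ has $q$-expansion in $\Z[[q]]$. Recall that
such $\phi$ form a lattice which spans $M_{4m}(\Gamma_1(N^2))$. Let $L_m$ be
the $\cO$-span of $\Lambda_m$ in $\cO[[q]]$. Then $L_m\subset L_{m+1}$ and
$L_mL_{m'}\subset L_{m+m'}$.

Let $\mu$ be the index of $\Gamma_1(N^2)$ in $\SL_2(\Z)$. By Sturm's theorem
\cite{Sturm}, if the coefficients of $\phi$ up to $q^{\mu m}$ are even, then
all its coefficients are even. So $\Lambda_m/2\Lambda_m$ injects into
$\F_2[q]/(q^{\mu m+1})$. Consequently $\Lambda_m\otimes\Z_2$ has a basis
$(\phi_i)$ for which there are indices $n_i\le\mu m$ such that the
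coefficient of $q^{n_j}$ in $\phi_i$ is $1$ if $i=j$ and $0$ otherwise. On
power series over any $\Z_2$-algebra, define
\[
\pi_m\Bigl(\sum_nb_nq^n\Bigr)=\sum_ib_{n_i}\phi_i.
\]
This operator commutes with homomorphisms of the coefficient algebra. It maps
$\cO[[q]]$ into $L_m$, it is the identity on $L_m[1/2]$, and it kills every
series divisible by $q^{\mu m+1}$.

\begin{prop}\label{oc}
For each $e$ there are an integer $b\ge1$ and elements $g_j\in L_{b(j+1)}$
such that
\begin{equation}\label{katz}
G_e(\rho)=\sum_{j\ge0}2^jg_j.
\end{equation}
\end{prop}

\begin{proof}
Consider the series
\[
\mathbf G=\Bigl(\sum_{n\equiv e\ (\mathrm{mod}\ N)}\mathbf a_n
\exp\bigl(\tfrac\sigma2\log\tfrac ne\bigr)q^n\Bigr)^N
\exp\bigl(-\tfrac{N(\sigma+1)}4\log E\bigr).
\]
We have $\log(n/e)\in N\Z_2$ and $\log E\in16q\Z_2[[q]]$. By the choice of
$N$, the arguments of the exponentials have norm at most $1/4$, coefficient
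by coefficient. So $\mathbf G\in A^\circ[[q]]$. If $\rho'$ has weight $k'$
and $z(\rho')\in B(s)$, then the first exponential takes the value
$\kappa(n/e)^{k'-1}$ at $\rho'$. Hence by \eqref{special}
\[
\mathbf G(\rho')=\kappa(e)^{N(1-k')}G_e(\rho'),
\]
and the constant in front is a unit.

Let $f$ be a cuspidal eigenform of level one and weight $k'\le4m/N$. The
series $F_e(\rho_f)$ is a linear combination of the translates
$f(\tau+j/N)$, so it lies in $M_{k'}(\Gamma_1(N^2))$. Its coefficients are
algebraic. Therefore $\mathbf G(\rho_f)$ lies in
$L_{Nk'/4}[1/2]\subset L_m[1/2]$, and is fixed by $\pi_m$.

Each coefficient of $\mathbf G-\pi_m\mathbf G$ is thus an element of
$A^\circ$ to which Proposition \ref{key} applies, with $W=4m/N$. Write
$G=G_e(\rho)$. We find that for large $m$ all coefficients of $G-\pi_mG$ have
absolute value at most $2^{-4\vep m/N}$. If $b$ is large enough, it follows
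that $G\equiv\pi_{bj}G\pmod{2^j}$ for all $j\ge1$. Take $g_0=\pi_bG$, and
\[
g_j=2^{-j}\bigl(\pi_{b(j+1)}G-\pi_{bj}G\bigr)\qquad(j\ge1).
\]
Each $g_j$ lies in $\cO[[q]]$ and is fixed by $\pi_{b(j+1)}$, so it lies in
$L_{b(j+1)}$.
\end{proof}

\noindent{\bf Remark:} Formula \eqref{katz} is an expansion of the kind by
which Katz describes overconvergent modular functions. We use only the
formula, and none of that theory.

\section{Two lemmas}\label{lemmas}

We write $q=\exp(2\pi i\tau)$. For $\gamma=\mat abcd$ of positive determinant
we put
\[
(f|\gamma)(\tau)=(\det\gamma)^{k/2}(c\tau+d)^{-k}f(\gamma\tau).
\]
Let $\rho$ satisfy the hypotheses of Theorem \ref{two}. By \eqref{euler}, the
$a_n(\rho)$ lie in $\cO_K$, and their conjugates are bounded by a fixed power
of $n$. In particular $F$ and the $F_e=F_e(\rho)$ are holomorphic on the
upper half plane.

\begin{lemma}\label{alg}
For each $e$, the set $\{F_e|\gamma:\gamma\in\SL_2(\Z)\}$ is finite.
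\end{lemma}

\begin{proof}
Put $w=Nk/4$, $G=F_e^N/E^w$ and $J=\Delta/E^3\in L_3$, where $\Delta$ is the
discriminant form. It is enough to find a nonzero $P\in\Z[X,Y]$ with
$P(G,J)=0$. For $J$ is nonconstant and invariant under $\SL_2(\Z)$, so all
the $F_e|\gamma$ are then roots of the nonzero polynomial $P(X^N/E^w,J)$ over
the field of meromorphic functions on the upper half plane.

Let $D$ be a large integer. The constants $C_1,C_2,\dots$ below do not depend
on $D$ or $n$. For $0\le i,j<D$, the series
\[
E^{(w+3)D}G^iJ^j=F_e^{Ni}\,\Delta^j\,E^{w(D-i)+3(D-j)}\in\cO_K[[q]]
\]
is a product of at most $(N+w+4)D$ factors taken from $F_e$, $\Delta$ and
$E$. In each factor the conjugates of the coefficient of $q^n$ are at most
$(n+1)^{C_1}$ in absolute value. So in the product they are at most
$(n+1)^{C_2D}$.

Let $n_0=\lfloor D^2/(2[K:\Q])\rfloor$. We look for $P$, of degree less than
$D$ in each variable, such that $q^{n_0}$ divides $E^{(w+3)D}P(G,J)$. In a
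$\Z$-basis of $\cO_K$ this is a system of at most $D^2/2$ linear equations in
$D^2$ unknowns, with integer coefficients bounded by $D^{C_3D}$. By Siegel's
lemma it has a nonzero solution $P$ with integer coefficients bounded by
$D^{C_4D}$.

Suppose that $P(G,J)\ne0$, and let $\beta q^n$ be its leading term. Then
$n\ge n_0$, so $D\le C_5\sqrt n$. As $\beta q^n$ is also the leading term of
$E^{(w+3)D}P(G,J)$, we have $\beta\in\cO_K$, and the nonzero integer
$\mathrm N_{K/\Q}(\beta)$ has ordinary absolute value at most
$n^{C_6\sqrt n}$.

Now put $m=\lfloor n/(2b\mu)\rfloor$ and $m'=b(m+D)+3D$, with $b$ as in
Proposition \ref{oc}. Substitute \eqref{katz} in $P(G,J)$. A product
$g_{j_1}\cdots g_{j_i}J^j$ with $i,j<D$ and $j_1+\dots+j_i<m$ lies in
$L_{m'}$. Hence
\[
P(G,J)=u+2^mv,\qquad u\in L_{m'},\quad v\in\cO[[q]].
\]
For large $D$ we have $\mu m'\le n/2+\mu(b+3)C_5\sqrt n<n$, so $\pi_{m'}$
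kills $P(G,J)$. Applying $1-\pi_{m'}$ gives
\[
P(G,J)=2^m(v-\pi_{m'}v).
\]
Thus $\beta\in2^m\cO$. The other conjugates of $\beta$ are integral, so $2^m$
divides $\mathrm N_{K/\Q}(\beta)$. We obtain
\[
2^{\lfloor n/(2b\mu)\rfloor}\le n^{C_6\sqrt n}.
\]
Since $n\ge n_0$, this is false for large $D$. So $P(G,J)=0$.
\end{proof}

For our series $F$, the fact that a finite orbit implies a congruence
stabiliser is a case of the unbounded denominators theorem \cite{CDT}. The
Hecke relations allow a much shorter argument. It is in the spirit of the
observation of Serre and Thompson \cite{Thompson} that Hecke operators see
only the congruence part of a modular form.

\begin{lemma}\label{cong}
Let $k\ge2$ be even, and let $F=\sum_{n\ge1}a_nq^n$ have complex coefficients
of polynomial growth. Suppose that the orbit
$\Omega=\{F|\gamma:\gamma\in\SL_2(\Z)\}$ is finite, and that for every odd
prime $\ell$
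\begin{equation}\label{hecke}
F\big|\mat\ell001+\sum_{j=0}^{\ell-1}F\big|\mat1j0\ell\in\C F.
\end{equation}
Then $F\in M_k(\Gamma_0(M))$ for some $M$.
\end{lemma}

\begin{proof}
Choose $M\ge1$ such that $\mat1M01$ and $\mat10M1$ fix every element of
$\Omega$. Since $F(\tau)=O(1+(\operatorname{Im}\tau)^{-C})$ for some $C$,
each $f\in\Omega$ grows at most polynomially as
$\operatorname{Im}\tau\to\infty$ in a vertical strip. So it has an expansion
\[
f=\sum_{n\ge0}c_n(f)q^{n/M}.
\]
It remains to show that $\Gamma_0(M)$ fixes $F$.

No nonzero constant is fixed by $\mat10M1$, because $k>0$. So there is $n_1$
such that the elements of $\Omega$ are distinguished by their coefficients
$c_n$ with $1\le n\le n_1$. These finitely many numbers generate a field
$K_1$, in which the algebraic closure of $\Q$ is a number field. Hence, for
every large prime $\ell$, we have $\ell>\max(2,M,n_1)$ and the $\ell$th
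cyclotomic polynomial is irreducible over $K_1$.

We claim that for such $\ell$, every $\gamma=\mat\ell bcd\in\SL_2(\Z)$ with
$M\mid b$ and $M\mid c$ fixes $F$. The matrices in \eqref{hecke} represent
the orbits of $\SL_2(\Z)$, acting on the left, on integral matrices of
determinant $\ell$. So do their right translates by $U=\mat10c1$, and so do
\[
\alpha_\infty=\mat\ell001,\qquad\alpha_j=\mat1{Mj}0\ell\quad(j\bmod\ell).
\]
For $f\in\Omega$, the function $f|\alpha_j$ depends only on $j$ modulo
$\ell$. Since $F|U=F$, applying $U$ to \eqref{hecke} gives
\[
f_\infty|\alpha_\infty+\sum_{j\bmod\ell}f_j|\alpha_j\in\C F
\]
with $f_\infty,f_j\in\Omega$. The identities
\[
\mat100\ell U=\mat10{\ell c}1\alpha_0,\qquad
\mat\ell001U=\gamma\,\alpha_{-b/M}
\]
show that $f_0=F$ and $f_{-b/M}=F|\gamma$.

Take the coefficient of $q^{n/(M\ell)}$, for $1\le n\le n_1$. As
$\ell\nmid n$, neither $F$ nor $f_\infty|\alpha_\infty$ contributes, and we
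get
\[
\sum_{j\bmod\ell}c_n(f_j)\exp(2\pi inj/\ell)=0.
\]
By the irreducibility of the cyclotomic polynomial, $c_n(f_j)$ is independent
of $j$. So the $f_j$, for $j$ modulo $\ell$, are all equal. This proves the
claim.

Finally let $\gamma=\mat abcd\in\Gamma_0(M)$. If $c=0$, then clearly
$F|\gamma=F$. Otherwise, note that $F|\gamma$ does not change when $(a,b)$ is
replaced by $(a+tc,b+td)$ with $t\in\Z$. As $d$ is prime to $M$, we can
arrange that $M\mid b$. As $a$ is prime to $Mc$, Dirichlet's theorem allows
a further replacement, with $M\mid t$, that makes $a$ a large prime. The
claim now gives $F|\gamma=F$.
\end{proof}

\section{Proof of the theorems}

\subsection{Proof of Theorem \ref{two}}

The series $F$ is the sum of the finitely many $F_e$, so by Lemma \ref{alg}
its orbit under $\SL_2(\Z)$ is finite. By \eqref{euler} and multiplicativity,
the left side of \eqref{hecke} equals $\ell^{1-k/2}a_\ell(\rho)F$ for every
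odd prime $\ell$. Lemma \ref{cong} applies. \qed

\subsection{Proof of Theorem \ref{main}}

By the results of Tate and Serre quoted in the introduction we may assume
that $p\ge5$. By Theorem \ref{weight} we may twist, and assume that
$k=k(\rhobar)\le p+1$.

Suppose first that $\rhobar$ is reducible on $G_{\Q(\mu_p)}$. By Clifford's
theorem this restriction is a sum of two characters. They are distinct,
since otherwise $\rhobar$ would have abelian image. So $\rhobar$ is induced
from a character of the quadratic subfield of $\Q(\mu_p)$. Inducing the
Teichm\"uller lift of that character gives an odd irreducible dihedral Artin
representation unramified outside $p$. By Hecke it comes from a newform of
weight one and $p$-power level, and Theorem \ref{weight} finishes the proof
in this case.

Otherwise, take $\rho_p$ and $\rho_2$ as in Theorem \ref{KW}. By Lemma
\ref{hyp} and Theorem \ref{two}, some $M_k(\Gamma_0(M))$ contains a nonzero
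form $F$ with $T_\ell F=a_\ell F$ for all primes $\ell\nmid2M$. These
eigenvalues are not those of an Eisenstein series, because $\rhobar$ is
irreducible. So they are those of a cuspidal newform $f$ of weight $k$. By
Chebotarev's theorem, the $p$-adic and $2$-adic representations of $f$ are
$\rho_p$ and $\rho_2$. By \cite{Carayol}, the level of $f$ is therefore both
a power of $p$ and a power of $2$. Hence $f\in S_k(\SL_2(\Z))$, and $\rhobar$
arises from $f$. \qed

\section{Some remarks}

The two kinds of hypothesis in Theorem \ref{two} are used at separate places.
Proposition \ref{oc} holds for every representation of weight $k$, whether or
not it is de Rham or irreducible. The compatible system enters only through
the integrality and growth of the traces, in Section \ref{lemmas}. This is
why the argument never has to distinguish ordinary from non-ordinary
representations. The reducibility of the residual representation at $2$,
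which makes lifting theorems difficult there, is for us what makes the family
explicit.

The condition on the Sen weights cannot be dropped. The representation
$\rho_\Delta\otimes\chi$ has determinant $\chi^{13}$ and integral traces of
polynomial growth, but its Sen weights are $1$ and $12$. Its series is the
derivative $q\,d/dq$ of the odd part of $\Delta$, which is not a modular
form.

Level one is used in Section \ref{family}. With more ramification the
parameter space can have several components, and the method would need a
supply of classical points on the component containing $\rho$. We make no
claim about higher level.

\begin{thebibliography}{99}

\bibitem{Andre} Y.~Andr\'e, \emph{$G$-functions and geometry}, Aspects of
Mathematics E13, Vieweg, 1989.

\bibitem{Bellaiche} J.~Bella\"iche, \emph{Une repr\'esentation galoisienne
universelle attach\'ee aux formes modulaires modulo $2$}, C. R. Math. Acad.
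Sci. Paris 350 (2012).

\bibitem{BC} L.~Berger and P.~Colmez, \emph{Familles de repr\'esentations de
de Rham et monodromie $p$-adique}, Ast\'erisque 319 (2008).

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded
denominators conjecture}, J. Amer. Math. Soc. 38 (2025).

\bibitem{Carayol} H.~Carayol, \emph{Sur les repr\'esentations $\ell$-adiques
associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup.
19 (1986).

\bibitem{Chenevier} G.~Chenevier, \emph{The $p$-adic analytic space of
pseudocharacters of a profinite group and pseudorepresentations over
arbitrary rings}, in London Math. Soc. Lecture Note Ser. 414, 2014.

\bibitem{D04} L.~Dieulefait, \emph{Existence of families of Galois
representations and new cases of the Fontaine--Mazur conjecture}, J. Reine
Angew. Math. 577 (2004).

\bibitem{D07} L.~Dieulefait, \emph{The level $1$ case of Serre's conjecture
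revisited}, arXiv:0705.0457.

\bibitem{DP} L.~Dieulefait and A.~Pacetti, \emph{A simplified proof of
Serre's conjecture}, Rev. Real Acad. Cienc. Exactas Fis. Nat. Ser. A-Mat. 117
(2023), article 153.

\bibitem{Edix} B.~Edixhoven, \emph{The weight in Serre's conjectures on
modular forms}, Invent. Math. 109 (1992).

\bibitem{Faltings} G.~Faltings, \emph{Hodge--Tate structures and modular
forms}, Math. Ann. 278 (1987).

\bibitem{Hatada} K.~Hatada, \emph{Eigenvalues of Hecke operators on
$\SL(2,\Z)$}, Math. Ann. 239 (1979).

\bibitem{Khare} C.~Khare, \emph{Serre's modularity conjecture: the level one
case}, Duke Math. J. 134 (2006); arXiv:math/0504080.

\bibitem{KW} C.~Khare and J.-P.~Wintenberger, \emph{On Serre's conjecture for
$2$-dimensional mod $p$ representations of $\mathrm{Gal}(\aQ/\Q)$}, Ann. of
Math. 169 (2009). Theorem numbers refer to arXiv:math/0412076.

\bibitem{KW2} C.~Khare and J.-P.~Wintenberger, \emph{Serre's modularity
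conjecture (I), (II)}, Invent. Math. 178 (2009).

\bibitem{Kisin} M.~Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$},
J. Amer. Math. Soc. 22 (2009).

\bibitem{Mark} G.~N.~Markshaitis, \emph{On $p$-extensions with one critical
number}, Izv. Akad. Nauk SSSR Ser. Mat. 27 (1963).

\bibitem{OAI} OpenAI, \emph{Fontaine--Mazur modularity at the prime $2$},
preprint, September 2026, github.com/openai/math.

\bibitem{PanFM} L.~Pan, \emph{The Fontaine--Mazur conjecture in the
residually reducible case}, J. Amer. Math. Soc. 35 (2022).

\bibitem{PanLA} L.~Pan, \emph{On locally analytic vectors of the completed
cohomology of modular curves}, Forum Math. Pi 10 (2022).

\bibitem{Ribet} K.~Ribet, \emph{Report on mod $\ell$ representations of
$\mathrm{Gal}(\aQ/\Q)$}, in Motives, Proc. Sympos. Pure Math. 55, part 2,
1994.

\bibitem{Schoof} R.~Schoof, \emph{Abelian varieties over $\Q$ with bad
reduction in one prime only}, Compos. Math. 141 (2005).

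\bibitem{Sen} S.~Sen, \emph{The analytic variation of $p$-adic Hodge
structure}, Ann. of Math. 127 (1988); \emph{An infinite dimensional
Hodge--Tate theory}, Bull. Soc. Math. France 121 (1993).

\bibitem{SerreOe} J.-P.~Serre, \emph{\OE uvres}, vol.~III, Springer, 1986.

\bibitem{Serre87} J.-P.~Serre, \emph{Sur les repr\'esentations modulaires de
degr\'e $2$ de $\mathrm{Gal}(\aQ/\Q)$}, Duke Math. J. 54 (1987).

\bibitem{Skinner} C.~Skinner, \emph{A note on the $p$-adic Galois
representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).

\bibitem{Sturm} J.~Sturm, \emph{On the congruence of modular forms}, in
Lecture Notes in Math. 1240, Springer, 1987.

\bibitem{Tate} J.~Tate, \emph{The non-existence of certain Galois extensions
of $\Q$ unramified outside $2$}, in Contemp. Math. 174, 1994.

\bibitem{Tay89} R.~Taylor, \emph{On Galois representations associated to
Hilbert modular forms}, Invent. Math. 98 (1989).

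\bibitem{Tay02} R.~Taylor, \emph{Remarks on a conjecture of Fontaine and
Mazur}, J. Inst. Math. Jussieu 1 (2002).

\bibitem{Tay06} R.~Taylor, \emph{On the meromorphic continuation of degree
two $L$-functions}, Doc. Math., Extra Volume (2006).

\bibitem{Thompson} J.~G.~Thompson, \emph{Hecke operators and noncongruence
subgroups} (with a letter from J.-P.~Serre), in Group theory (Singapore,
1987), de Gruyter, 1989.

\bibitem{Zhang} X.~Zhang, \emph{On the Fontaine--Mazur conjecture for $p=3$},
preprint.

\end{thebibliography}

\end{document}
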